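\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}

\title{A Tree-Sensitive Approximation Algorithm for TSP\\ at and near Half Integral Solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We round any half-integral solution $x$ of the subtour LP for metric TSP, deterministically, to a tour of cost at most $\frac83c(x)-\frac43M$. Here $M\le c(x)$ is the cost of a minimum spanning tree with its longest edge counted twice. The ratio is therefore the optimal $4/3$ when this tree bound is tight, and it degrades linearly with the slack. Together with Christofides' algorithm, this gives ratio $10/7$ for every half-integral solution. It also gives an explicit ratio below $3/2$ with respect to every LP solution, half-integral or not, that dominates $\alpha x$ for some $\alpha>2/3$.
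\end{abstract}

\section{Introduction}

Metric TSP asks for a cheapest Hamiltonian cycle through $n\ge3$ points of a metric space. The algorithm of Christofides and Serdyukov \cite{Chr,Ser} loses a factor $3/2$, even against the value $\LP$ of the subtour relaxation \cite{Wol}. For arbitrary instances, Karlin, Klein and Oveis Gharan lowered this factor by a very small constant \cite{KKO22}. The conjectured integrality gap is $4/3$.

Half-integral LP solutions are a central test case, because Schalekamp, Williamson and van Zuylen conjectured that they attain the gap \cite{SWZ}. For such solutions Karlin, Klein and Oveis Gharan proved the ratio $1.49993$ \cite{KKO20}. Gupta et al.\ improved it to $1.49842$ \cite{GLL}, and Klein and Taziki to $1.49776$ for optimal solutions \cite{KT}. The target is the following.

\begin{conjecture}\label{conj}
For every half-integral solution $x$, there is a tour of cost at most $\frac43c(x)$.
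\end{conjecture}

This is known for graphic instances with a half-integral optimum \cite{MS}, for cycle cut solutions \cite{JKW}, and for solutions whose support splits into short closed trails \cite{Bha}. On cycle cut solutions, the max entropy algorithm has ratio at most $10/7$ \cite{JKW26}.

Let $M$ be the cost of a minimum spanning tree plus the cost of its longest edge. Then $M\le\LP$, and the analysis of Christofides' algorithm is weakest when $M=\LP$. Our guarantee is strongest in that case.

\begin{theorem}\label{thm:main}
Given a half-integral solution $x$ of the subtour LP, a deterministic polynomial time algorithm finds a tour of cost at most
\[
\min\Big\{\tfrac83c(x)-\tfrac43M,\ M+\tfrac12\LP\Big\}\ \le\ \tfrac87c(x)+\tfrac27\LP\ \le\ \tfrac{10}7c(x).
\]
In particular, if $M\ge(1-\epsilon)c(x)$, the cost is at most $\frac43(1+\epsilon)c(x)$.
\end{theorem}

At $\epsilon=0$ the constant $4/3$ is optimal. The standard lower bound example, two triangles joined by three long paths, has $M=c(x)=n$. The middle expression beats $\frac32\LP$ whenever $c(x)<\frac{17}{16}\LP$, so the instance need not have a half-integral optimum. The same tour also rounds solutions that are not half-integral.

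\begin{theorem}\label{thm:near}
Let $z$ be any solution of the subtour LP with $z\ge\alpha x$, where $\frac23\le\alpha\le1$. Then the tour of Theorem~\ref{thm:main} costs at most
\[
\Big(\frac32-\frac{3\alpha-2}{20-6\alpha}\Big)c(z).
\]
\end{theorem}

Theorem~\ref{thm:near} is a statement about rounding feasible solutions. If $\alpha>2/3$ and $z$ is optimal, then every cut tight for $z$ is tight for $x$, so $x$ is optimal too.

We do not prove Conjecture~\ref{conj}. Our worst case over half-integral solutions is $10/7$, and the end of Section~\ref{sec:proof} identifies what is missing.

\subsection{Overview of algorithm}

We first delete edges from the support of $x$. The remaining graph $H$ is $2$-edge-connected and keeps at most three edges of every minimum cut that arises in Kruskal's algorithm. We then take an even subgraph of $H$ that uses each edge with probability $2/3$, and connect its components as cheaply as possible with doubled edges.

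Several ingredients come from earlier work. The $2/3$ distribution, and the saving from two edges that are never both absent, are due to M\"omke and Svensson \cite{MS}. Balancing such a tour against a second one is in the spirit of \cite{MS,SV}. Working through a hierarchy of minimum cuts while prescribing their edge patterns follows \cite{KKO20,HN,JKW}. Pairing the edges at each vertex into trails is as in \cite{BS,Bha}. Our use of two disjoint directed paths is related to low-high orders \cite{GT}.

\section{Our Algorithm}

For a vertex set $S$, let $\delta(S)$ be the set of edges with one end in $S$. We write $d_H(S)$ for the number of such edges in a graph $H$, and $H/S$ for $H$ with $S$ contracted and loops deleted.

\subsection{Held-Karp Relaxation}

The subtour LP minimizes $c(z)=\sum_e c_ez_e$ over $z\ge0$, subject to $z(\delta(v))=2$ for all $v$ and $z(\delta(S))\ge2$ for all $\emptyset\ne S\subsetneq V$.

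Fix a half-integral solution $x$, and let $G=(V,E)$ have $2x_e$ copies of each edge $e$. Then $G$ is $4$-regular and $4$-edge-connected, and $c(E)=2c(x)$. Write $d=d_G$. A set $S$ is \emph{tight} if $d(S)=4$. All degrees are even, so every other cut has at least $6$ edges. A cut is \emph{proper} if both sides have at least two vertices.

\subsection{Clusters}

For $t\ge0$, join all pairs of points at distance at most $t$. Let $\cS_t$ be the set of components of this graph if there are at least two, and let $\cS_t=\emptyset$ otherwise. The members of the families $\cS_t$ are the \emph{clusters}. They form a laminar family, and Kruskal's algorithm gives
\[
M=\int_0^\infty|\cS_t|\,dt.
\]
Every edge leaving a member of $\cS_t$ costs more than $t$. Hence $M\le c(z)$ for every LP solution $z$.

\subsection{Even subgraphs}

An edge set is \emph{even} if all its degrees are even.

\begin{fact}\label{fact:even}
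If $H$ is $2$-edge-connected, one can list in polynomial time a distribution over even sets $C\subseteq E(H)$ that contains each edge with probability exactly $2/3$.
\end{fact}
\begin{proof}
The convex hull of the even sets consists of the vectors $p\in[0,1]^{E(H)}$ with $p(A)-p(D\setminus A)\le|A|-1$ for every cut $D$ and every $A\subseteq D$ of odd size \cite{EJ,BG}. For $p\equiv2/3$ this reads $|A|+3\le2|D|$, which holds when $|D|\ge2$. Linear optimization over even sets is a $T$-join problem, so the decomposition can be computed \cite{GLS}.
\end{proof}

\subsection{Description of Algorithm}

The algorithm relies on the following theorem, proved in Section~\ref{sec:structure}.

\begin{theorem}\label{thm:H}
Let $G$ be $4$-regular and $4$-edge-connected, and let $\cL$ be a laminar family of tight sets. One can find in polynomial time a $2$-edge-connected spanning subgraph $H$ with $d_H(S)\le3$ for all $S\in\cL$.
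\end{theorem}

\begin{enumerate}
\item Find $H$ by applying Theorem~\ref{thm:H} to the tight clusters.
\item For each $C$ listed by Fact~\ref{fact:even}, find a cheapest set of edges of the complete graph that makes $(V,C)$ connected. Add two copies of it to $C$, and shortcut to a tour.
\item Return the cheapest of these tours and Christofides' tour.
\end{enumerate}

\section{Tools}

\begin{lemma}[Gluing]\label{lem:glue}
If $H/S$ and $H/\overline S$ are $2$-edge-connected and $d_H(S)\le3$, then $H$ is $2$-edge-connected.
\end{lemma}
\begin{proof}
Each component of $H[S]$ sends at least two edges to $\overline S$, so $H[S]$ is connected. The same holds for $H[\overline S]$. A cut that splits both sets therefore has at least two edges. Any other cut is a cut of one of the two contractions.
\end{proof}

\begin{lemma}[Two orders]\label{lem:orders}
Let $s$ be a vertex of a $2$-edge-connected loopless graph. There are two orders of the vertices, both starting at $s$, with the following properties.
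\begin{itemize}
\item In each order, every vertex other than $s$ has an edge to an earlier vertex.
\item Every vertex other than $s$ of degree three has two such edges in at least one of the orders.
\end{itemize}
\end{lemma}
\begin{proof}
Consider a block, and let $v_1$ be its vertex nearest to $s$. Take an $st$-numbering $v_1,\dots,v_k$ of the block \cite{LEC}. Thus $v_k$ is adjacent to $v_1$, and each of $v_2,\dots,v_{k-1}$ has a lower and a higher neighbor.

Start both orders with $s$, and treat the blocks outward from $s$. Append $v_2,\dots,v_k$ to the first order and $v_k,\dots,v_2$ to the second. This gives the first property.

A vertex of degree three is not a cut vertex, so its edges lie in one block. If it is not $s$, each of these edges leads to an earlier vertex in at least one order. Two of the three do so in the same order.
\end{proof}

\section{Overview of Analysis}

Both the cost of $C$ and the cost of connecting it are integrals over the threshold $t$. So one distribution of $C$ can be analyzed separately at each threshold.

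At a fixed threshold, a tight cluster pays $4/3$ whether $H$ keeps two or three of its edges. The LP pays at least $1$ for it. A cluster that is not tight may pay more, but it also makes $M$ smaller than $c(x)$.

The main work is Theorem~\ref{thm:H}. We cut $G$ into pieces along tight sets and solve each piece by adding ears. An Eulerian orientation ensures that no vertex is asked for a fourth edge.

\section{Structural lemmas}\label{sec:structure}

A \emph{pairing} splits four edges into two pairs. A subset of these four edges is \emph{admissible} if it has two or three elements and meets both pairs.

\begin{lemma}[Piece lemma]\label{lem:piece}
Let $K$ be loopless, $4$-regular and $4$-edge-connected, with at least three vertices and no proper tight cut. Fix a root $r$ and a pairing of $\delta(v)$ for every $v\ne r$.

Then $\delta(r)$ has a pairing with the following property. For each admissible $R\subseteq\delta(r)$, there is a $2$-edge-connected spanning subgraph $H$ with $H\cap\delta(r)=R$ and with $H\cap\delta(v)$ admissible for all $v\ne r$. The pairing and $H$ can be found in polynomial time.
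\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:H} from Lemma~\ref{lem:piece}]
Fix $r\in V$, and replace each set of $\cL$ that contains $r$ by its complement. Extend $\cL$ to a maximal laminar family of tight subsets of $V\setminus\{r\}$. This family contains $V\setminus\{r\}$ and all its singletons.

We show by induction that each $S\in\cL$ has a pairing of $\delta(S)$ with the following property. Every admissible $R\subseteq\delta(S)$ is the set of boundary edges of a $2$-edge-connected spanning subgraph of $G/\overline S$ that has at most three edges in $\delta(S')$ for every $S'\in\cL$ with $S'\subseteq S$.

For a singleton, any pairing works. For a larger $S$, contract each child of $S$ to a vertex and contract $\overline S$ to a root. By maximality, the resulting piece has no proper tight cut. Apply Lemma~\ref{lem:piece} with the pairings of the children. Each child receives an admissible set, which induction extends to its inside. By Lemma~\ref{lem:glue}, expanding the children one at a time preserves $2$-edge-connectivity.

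Taking $S=V\setminus\{r\}$ proves the theorem. The family is extended by minimum cut computations, the pairings are computed bottom-up, and the subgraphs are computed top-down.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:piece}]
Suppose first that $K$ has three vertices $r,a,b$, so that it is a doubled triangle. Pair the parallel edges at $r$. If $|R|=2$, add both edges $ab$. Otherwise, say $R$ has two edges to $a$ and one edge $e$ to $b$. Add an edge $ab$ that is not paired with $e$ at $b$. Both subgraphs have the required properties.

Now let $K$ have at least four vertices. Then $K$ is simple, since the ends of two parallel edges would form a proper tight set.

\paragraph{Strands.}
Call each of the two pairs at a vertex $v\ne r$ a \emph{pass}. Following the passes splits the edges into \emph{strands}. Two of them are \emph{open} trails from $r$ to $r$, and the others are \emph{closed} trails avoiding $r$. Closed strands have length at least three.

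At $r$, pair the two end edges of each open strand. Given $R$, direct each open strand so that it starts with an edge of $R$, and direct each closed strand either way. Every pass now has one entering and one leaving arc. The orientation is Eulerian, so every cut has at least two arcs in each direction.

\paragraph{The state.}
We grow a $2$-edge-connected subgraph $H$ on a vertex set $W$, starting from $W=\{r\}$. At any time at most one arc $q$, from $W$ to a vertex $z_0\notin W$, is \emph{promised}. It will be added to $H$ when $z_0$ joins $W$. We use three terms.
\begin{itemize}
\item A pass is \emph{touched} if it contains an edge of $H$, or if $q$ is its leaving arc.
\item An arc is \emph{live} if it enters an untouched pass. Arcs entering $r$ are not live.
\item A closed strand is \emph{fresh} if none of its passes is touched.
\end{itemize}
We maintain two invariants.
\begin{enumerate}
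\item[(I1)] Each $v\in W\setminus\{r\}$ has degree at most three in $H$ and is the tail of at most one live arc. If $v$ is the tail of a live arc or has an untouched pass, its degree is two.
\item[(I2)] Each fresh strand of odd length has at least two passes at vertices outside $W$.
\end{enumerate}
Reversing a fresh strand preserves both invariants. The same is true of promising an arc of a fresh strand that leaves $W$.

If a vertex $v\in W$ has an untouched pass, then its other pass lies entirely in $H$. So only the leaving arc of the untouched pass can be a live arc out of $v$.

\paragraph{Starting.}
Both arcs leaving $r$ belong to $R$. If $|R|=2$, we go straight to the general step below. Its first application uses both arcs.

If $|R|=3$, take a directed cycle through $r$ that ends with the third edge of $R$. Shorten it as long as one of the following is possible.
\begin{itemize}
\item Start instead with the other arc leaving $r$, if its head is on the cycle.
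\item Use a chord lying on a closed strand that has no edge on the cycle, reversing that strand if needed.
\end{itemize}
Let $H$ be the final cycle, and promise the unused arc leaving $r$. Invariant (I1) is clear. No two consecutive passes of a fresh strand lie at vertices of $W$, which gives (I2).

\paragraph{Ears.}
A \emph{target} is an untouched pass whose leaving arc is not live. Suppose there is a target, at a vertex $m$. An \emph{ear} for it is defined as follows.
\begin{itemize}
\item If $m\notin W$, it consists of two internally disjoint directed paths from $W$ to $m$.
\item If $m\in W$, it is one directed path from $W$ that ends with the entering arc of the target.
\end{itemize}
Inner vertices of the paths lie outside $W$. If the ear contains $z_0$, we require it to contain $q$.

An ear exists. For $m\in W$ this follows from strong connectivity. For $m\notin W$, no single arc separates $m$ from $W$. Suppose a single vertex $w\notin W\cup\{m\}$ does. Then some set $Y\ni m$, disjoint from $W\cup\{w\}$, is entered only by the two arcs leaving $w$. So $Y$ is tight, and its complement contains $r$ and $w$. This forces $Y=\{m\}$, contradicting simplicity. Menger's theorem now gives the two paths. In either case, if $z_0$ is an inner vertex of a path, restart that path with $q$.

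Adding an ear preserves $2$-edge-connectivity and touches the target. It also preserves (I1), by the following checks.
\begin{itemize}
\item A starting vertex other than $r$ spends its only live arc and gets degree three. Both its passes are then touched.
\item An inner vertex gets degree two and has one leaving arc left.
\item If $m\notin W$, it gets degree two, and its leaving arc in the target is not live.
\item If $m\in W$, it gets degree three and touches both its passes. It is the tail of no live arc, before or after the step.
\end{itemize}

\paragraph{Improving the ear.}
To preserve (I2), we improve the ear before adding it. Call an inner vertex \emph{straight} if its two ear edges form a pass. Call a fresh strand \emph{idle} if it has no edge on the ear. Every ear vertex on an idle strand is a straight inner vertex and has only one pass on an idle strand.

A \emph{detour} is a path of at most three edges, lying on distinct idle strands, whose inner vertices avoid $W$ and the ear. By reversing idle strands, we can direct a detour either way. An inner vertex of a detour has its two passes on different idle strands. It is therefore not $z_0$, and the detour does not go straight through it. Apply these two moves for as long as possible.
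\begin{enumerate}
\item[(M1)] If a detour joins two straight vertices of the same path, use it in place of the segment between them.
\item[(M2)] If a detour joins a straight vertex $a\ne z_0$ to $W$, use it in place of the part of the path before $a$. Do the same if it joins $a$ to $z_0$ and $z_0$ is off the ear, this time starting with $q$.
\end{enumerate}
Each move gives an ear for the same target with fewer straight vertices. So the process stops after at most $|V(K)|$ moves.

\paragraph{Critical strands.}
Call an idle strand $Q$ \emph{critical} if it has odd length, avoids $W$, and has at most one pass off the ear. Since (M1) does not apply, consecutive ear vertices on $Q$ lie on different paths of the ear. As $Q$ has odd length, it has exactly one pass off the ear, at a vertex $z_Q$. Moreover, the two neighbors of $z_Q$ on $Q$ lie on different paths. By (M2), $z_Q\ne z_0$.

Suppose the other pass of $z_Q$ lies on an idle strand $Q'$, and let $w$ be a neighbor of $z_Q$ in that pass. We claim that
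\begin{equation}\label{eq:free}
w\notin W,\qquad w\text{ is off the ear},\qquad w\ne z_{Q''}\text{ for all critical }Q''.
\end{equation}
Note that $Q'\ne Q$. Each way of violating the claim gives a move.
\begin{itemize}
\item If $w\in W$, go from $w$ through $z_Q$ to a neighbor of $z_Q$ on $Q$ other than $z_0$. Then (M2) applies.
\item If $w$ is on the ear, go from $w$ through $z_Q$ to its neighbor on $Q$ that lies on the same path as $w$. Then (M1) applies.
\item Suppose $w=z_{Q''}$. Then $Q''\ne Q$. Also $Q''\ne Q'$, because $Q'$ has two passes off the ear. Extend the edge $z_Qw$ along $Q$ and along $Q''$ to the first path of the ear. Then (M1) applies.
\end{itemize}
This proves \eqref{eq:free}. In particular, different critical strands have different vertices $z_Q$.

\paragraph{The general step.}
Add the improved ear to $H$. For each critical strand $Q$, also add both edges of $Q$ at $z_Q$. The vertices of $Q$ other than $z_Q$ and its two neighbors form a path with an even number of vertices. Add a perfect matching of that path.

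Every ear vertex on $Q$ now has degree three, $z_Q$ has degree two, and all passes of $Q$ are touched. Thus (I1) and $2$-edge-connectivity still hold.

To check (I2), let $Q'$ be an odd strand that is still fresh. Here $W$ denotes the vertex set before the step. There are three cases.
\begin{itemize}
\item \emph{$Q'$ contains some $z_Q$.} By \eqref{eq:free}, the two neighbors of $z_Q$ on $Q'$ remain outside $H$.
\item \emph{$Q'$ contains no $z_Q$ and avoids $W$.} It is not critical, so it keeps two passes outside $H$.
\item \emph{$Q'$ contains no $z_Q$ and meets $W$.} By (I2), it has two passes outside $W$ that are each adjacent along $Q'$ to a vertex of $W$. By (M2), they remain outside $H$ unless one of them is at $z_0$ and $z_0$ is on the ear. In that event the old promise has just been fulfilled. Direct $Q'$ so that the edge from $W$ to the other pass leaves $W$, and promise that arc. Now $Q'$ is no longer fresh.
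\end{itemize}
The last event occurs for at most one strand, since $z_0$ has at most one pass on a fresh strand. So both invariants hold, and at most one arc is promised.

\paragraph{Finishing.}
Suppose there is no target. A strand that is not fresh and has an untouched pass would contain a target. So every untouched pass lies on a fresh strand. In particular no arc is promised, since a promised arc enters an untouched pass on a strand that is not fresh.

If $W\ne V(K)$, any arc leaving $W$ lies on a fresh strand. Promise one such arc. This creates a target, and we continue. Every step touches a new pass, so we eventually reach $W=V(K)$ with no target.

By (I2), all remaining fresh strands have even length. Add every second edge of each. A vertex with an untouched pass had degree two and gains exactly one edge, which lies in that pass.

Now every $v\ne r$ has degree at most three and an edge of $H$ in each pass. Both arcs leaving $r$ have been used. An arc entering $r$ was used only at the start, in the case $|R|=3$. Hence $H\cap\delta(r)=R$.
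\end{proof}

\section{Proof of Main Theorem}\label{sec:proof}

Let $H$ be the subgraph from step 1, and let $C$ be drawn as in Fact~\ref{fact:even}. Let $\kappa_t$ be the number of components formed by $C$ together with all edges of the complete graph of cost at most $t$.

\begin{lemma}\label{lem:components}
For every $t\ge0$,
\[
\mathbb E[\kappa_t-1]\le\tfrac13|\cS_t|-\tfrac16\big|\{S\in\cS_t:d_H(S)=3\}\big|.
\]
\end{lemma}
\begin{proof}
If $\cS_t=\emptyset$, both sides are zero. Otherwise, contract each member of $\cS_t$ in $H$. Apply Lemma~\ref{lem:orders} to the result, with any vertex $s$.

Fix one of the two orders. The first vertex of a component not containing $s$ has no edge of $C$ to an earlier vertex. For any given vertex other than $s$, this happens with probability at most $1/3$.

At a vertex of degree three, the number of edges of $C$ is even and has mean two, so it always equals two. If two of the three edges lead to earlier vertices, the probability above is therefore zero.

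Let $b=|\cS_t|$, and let $b_3$ be the number of vertices of degree three. Averaging over the two orders gives
\[
\mathbb E[\kappa_t-1]\le\tfrac13(b-1)-\tfrac16(b_3-1)\le\tfrac13b-\tfrac16b_3.\qedhere
\]
\end{proof}

Let $I_t$ be the set of edges of $G$ that cost more than $t$ and leave no member of $\cS_t$. Then
\begin{equation}\label{eq:cost}
2c(x)=c(E)=\int_0^\infty\Big(\frac12\sum_{S\in\cS_t}d(S)+|I_t|\Big)dt.
\end{equation}
Put $f(4)=4/3$, and $f(d)=(d+2)/3$ for $d\ge6$.

\begin{lemma}\label{lem:tour}
The cheapest tour found in step 2 has cost $A$ satisfying
\[
A\le\int_0^\infty\Big(\sum_{S\in\cS_t}f(d(S))+\frac23|I_t|\Big)dt.
\]
\end{lemma}
\begin{proof}
By Kruskal's algorithm, connecting $(V,C)$ costs $\int_0^\infty(\kappa_t-1)\,dt$. Also,
\[
\mathbb E[c(C)]=\frac23c(H)\le\int_0^\infty\Big(\frac13\sum_{S\in\cS_t}d_H(S)+\frac23|I_t|\Big)dt.
\]
Add twice the bound of Lemma~\ref{lem:components}. A cluster $S$ then contributes
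\begin{equation}\label{eq:cluster}
\tfrac13d_H(S)+\tfrac23-\tfrac13\mathbf 1[d_H(S)=3].
\end{equation}
If $S$ is tight, then $d_H(S)\in\{2,3\}$ and \eqref{eq:cluster} equals $4/3$. Otherwise it is at most $(d(S)+2)/3$. The cheapest tour costs no more than the expectation.
\end{proof}

Christofides' tour has cost $B\le M+\frac12\LP$, by Wolsey's bound on the matching \cite{Wol}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have $f(d)\le\frac23d-\frac43$ for $d=4$ and for all $d\ge6$. Lemma~\ref{lem:tour} and \eqref{eq:cost} therefore give
\[
A\le\tfrac43c(E)-\tfrac43M=\tfrac83c(x)-\tfrac43M.
\]
Finally,
\[
\min(A,B)\le\tfrac37\big(\tfrac83c(x)-\tfrac43M\big)+\tfrac47\big(M+\tfrac12\LP\big)=\tfrac87c(x)+\tfrac27\LP.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:near}]
Set $\lambda=\frac{9\alpha-6}{10-3\alpha}\in[0,\frac37]$ and $\mu=1+\frac\lambda3$. Then $\mu\alpha=(6+10\lambda)/9$. Since $z\ge\alpha x$,
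\[
c(z)\ge\int_0^\infty\Big(\frac12\sum_{S\in\cS_t}z(\delta(S))+\frac\alpha2|I_t|\Big)dt.
\]
We show that $\lambda A+(1-\lambda)M\le\mu\,c(z)$ by comparing the integrands term by term.
\begin{itemize}
\item For a tight cluster $S$, we have $\lambda f(4)+1-\lambda=\mu\le\frac\mu2z(\delta(S))$.
\item For a cluster with $d(S)=d\ge6$, we have $z(\delta(S))\ge\alpha d/2$, and
\[
\frac{\mu\alpha d}4-\big(\lambda f(d)+1-\lambda\big)=\frac{(3-\lambda)(d-6)}{18}\ge0.
\]
\item For an edge of $I_t$, we have $\frac23\lambda\le\frac{3+5\lambda}9=\frac{\mu\alpha}2$.
\end{itemize}
Since $B\le M+\frac12c(z)$, it follows that
\[
\min(A,B)\le\Big(\mu+\frac{1-\lambda}2\Big)c(z)=\Big(\frac32-\frac\lambda6\Big)c(z),
\]
which is the stated bound.
\end{proof}

The only loss against $4/3$ comes from clusters that are not tight. Suppose $H$ could also be chosen to omit, in expectation, two edges from the cut of each such cluster. Then \eqref{eq:cluster} would have expectation at most $d(S)/3$, and Conjecture~\ref{conj} would follow from \eqref{eq:cost}. We have not been able to prove this strengthening of Theorem~\ref{thm:H}.

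\end{document}
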